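\documentclass[11pt]{article}
\usepackage{latexsym,amsmath,amssymb}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\cplx{{\mathbb C}}
\def\eps{{\varepsilon}}
\def\T{{\cal T}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\title{An inverse theorem for collinear triples in 3-space,\\
and incidences with few coplanar lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $P$ be a set of $m$ points in $\R^3$. We prove the following.

\medskip\noindent{\bf (1)}
Suppose that $m^2/K$ lines contain three points of $P$ each, where $K\ge\log m$,
that no line contains more than $K$ points, and that no plane contains more than
$m/K^{O(1)}$ points. Then $m/K^{O(1)}$ of the points have homogeneous coordinate
vectors that form a set of doubling $K^{O(1)}$ in $\R^4$. No algebraic assumption
is made on $P$.

\medskip\noindent{\bf (2)}
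If $P$ has $O(1)$ points on any line and at most $m^{0.99}$ on any plane, then it
has at most $m^2\exp(-(\log m)^{1/2-\eps})$ collinear triples, for any $\eps>0$
and large $m$. The exponent $1/2$ is optimal. If $P$ also lies on a surface of
constant degree, the bound is $O(m^{2-c})$.

\medskip\noindent{\bf (3)}
If $L$ is a set of $n$ lines, $O(1)$ of which lie in any plane, then the number of
incidences between $P$ and $L$ is
$O\bigl(m^{1/2}n^{3/4}\exp(-(\log\rho)^{1/2-\eps})+m+n\bigr)$, where
$\rho=2+n^{3/4}/m^{1/2}$. This sharpens the Guth--Katz bound, and here too the
exponent $1/2$ is optimal.
\end{abstract}

\section{Introduction}

\paragraph{The setup: Lines in space, few of which are coplanar.}
Write $I(P,L)$ for the number of incidences between a set $P$ of $m$ points and a
set $L$ of $n$ lines in $\R^3$. The work of Guth and Katz~\cite{GK} gives
\begin{equation}\label{eq:gk}
I(P,L)=O(m^{1/2}n^{3/4}+m+n)
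\end{equation}
when no plane contains more than $\sqrt n$ of the lines. Integer grids attain this
bound, but they do have many coplanar lines. Sharir and Solomon~\cite{SS} improved
(\ref{eq:gk}) for lines taken from a two- or three-dimensional algebraic family,
and posed the challenge of improving it for arbitrary lines with only $O(1)$ in
any plane. The question was also raised by Solomon and Zhang~\cite{SoZ}, who
constructed such configurations with $\Omega(m^{2/3}n^{1/2})$ incidences.

Polynomial partitioning turns a configuration that nearly attains (\ref{eq:gk})
into a smaller one with nearly quadratically many lines through three points. We
therefore need to understand point sets with many collinear triples.

\paragraph{Background: Collinear triples.}
In the plane, subgroups of cubic curves give $m$ points with about $m^2/6$
collinear triples and no four collinear points; see Green and Tao~\cite{GT} for
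the exact solution of this \emph{orchard problem}. Erd\H{o}s conjectured that a
set with no five collinear points has $o(m^2)$ collinear quadruples
(see~\cite{BMP}). Solymosi and Stojakovi\'c~\cite{SoSt} showed that
$m^2\exp(-O(\sqrt{\log m}))$ are possible, by projecting a high-dimensional
construction in the style of Behrend~\cite{Beh}.

The known structure theorems for this range place the points on a variety. Elekes
and Szab\'o~\cite{ES} treat points on plane curves of constant degree, and Bays,
Dobrowolski and Zou~\cite{BDZ} treat points on cubic surfaces. For unrestricted
points the available tool is the theorem of Ruzsa and Szemer\'edi~\cite{RS}, as
used by Solymosi~\cite{Sol}. It gives an $o(m^2)$ bound when the lines form no
triangle, with a saving that is known only as a function of $\log^*m$~\cite{Fox}.
It does not apply when triangles are allowed.

\paragraph{Background: Intersections of lines.}
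A point is \emph{$r$-rich} if it lies on at least $r$ of the given lines. A
\emph{regulus} is a nonsingular ruled quadric surface. Our main geometric tool is
the following.

\begin{theorem}[Guth and Katz~\cite{GK}]\label{th:gk}
Consider at most $N$ lines in $\R^3$.

\noindent(a) If every plane and every regulus contains $O(\sqrt N)$ of them, then
there are $O(N^{3/2})$ $2$-rich points.

\noindent(b) If every plane contains at most $B$ of them and $r\ge3$, then there
are $O(N^{3/2}/r^2+NB/r^3+N/r)$ $r$-rich points.
\end{theorem}

We also use the \emph{polynomial partitioning} theorem of~\cite{GK}. Given $m$
points in $\R^a$ and $E\ge1$, there is a nonzero polynomial $f$ of degree at most
$E$ such that each of the $O(E^a)$ components (\emph{cells}) of
$\R^a\setminus Z(f)$ contains $O(m/E^a)$ of the points. Here $Z(f)$ is the zero
set of $f$.

\paragraph{Our results.}
There is a simple source of collinear triples. If $A\subset\R^4$ has a small
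sumset, then the vectors $a$, $b$ and $a+b$, for $a,b\in A$, represent about
$|A|^2$ collinear triples among few points of projective 3-space. Our main
result, Theorem~\ref{th:inv}, is a converse with polynomial bounds. A point set
that is not concentrated on a line or a plane, and has nearly quadratically many
collinear triples, contains a large configuration of this kind.

Sets with a very small sumset contain many collinear points. This leads to the
bound $m^2\exp(-(\log m)^{1/2-\eps})$ for the orchard problem in space
(Theorem~\ref{th:orch}). Thus Erd\H{o}s's conjecture holds for all point sets
that are not concentrated on a plane, even with triples in place of quadruples.
For points on any surface of constant degree we save a power of $m$
(Theorem~\ref{th:surf}).

We then answer the challenge of~\cite{SS} by dividing the leading term of
(\ref{eq:gk}) by $\exp((\log\rho)^{1/2-\eps})$, where $\rho=2+n^{3/4}/m^{1/2}$
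(Theorem~\ref{th:inc}). We need only assume that $O(1)$ lines lie in any
\emph{pencil}, that is, pass through a common point and lie in a common plane.

Section~\ref{sec:low} shows that the exponent $1/2$ cannot be increased in
Theorem~\ref{th:orch} or in Theorem~\ref{th:inc}. In particular, no bound that
holds for all $m$ and $n$ can divide the leading term of (\ref{eq:gk}) by a power
of $\rho$. We do not determine the maximum number of incidences in the
intermediate ranges, such as $m=n$.

The proof applies Theorem~\ref{th:gk} to auxiliary lines that join \emph{nearby}
points of $P$. The idea of strengthening an incidence argument by restricting it
to nearby pairs is taken from Solymosi and Zahl~\cite{SZ}, who used it with the
Szemer\'edi--Trotter theorem.

\section{The structure of sets with many collinear triples}\label{sec:inv}

We regard $\R^3$ as part of projective space, and write $[v]$ for the point
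represented by a nonzero vector $v\in\R^4$. A \emph{lift} of a point set is a
choice of one representing vector for each of its points.

\begin{theorem}\label{th:inv}
There is an absolute constant $C$ for which the following holds. Let $P$ be a set
of $m$ points in $\R^3$, let $K\ge\max\{2,\log m\}$, and let $L$ be a set of at
least $m^2/K$ lines, each containing at least three points of $P$. Assume that no
line contains more than $K$ points of $P$, and that no pencil contains more than
$m/K^C$ lines of $L$.

\medskip\noindent(a) There are three lifts of $P$ such that at least $m^2/K^C$
lines of $L$ contain distinct points $z,y,x\in P$ whose respective lifts satisfy
$\hat z+\hat y=\hat x$.

\medskip\noindent(b) Some subset of $P$ of size at least $m/K^C$ has a lift
$A\subset\R^4$ with $|A+A|\le K^C|A|$ and $|A-A|\le K^C|A|$.
\end{theorem}

The condition on pencils holds if no plane contains more than $m/K^C$ points of
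$P$. Cubic curves show that some such condition is necessary.

\medskip\noindent{\bf Proof.}
We begin with an outline. If $(z,y,x)$ and $(z,y',x')$ are collinear triples,
then the lines $yy'$ and $xx'$ meet. This gives about $m^3$ intersecting pairs
among $m^2$ lines, just what Theorem~\ref{th:gk} permits. Now divide the points
into $M$ classes by a polynomial partition, and require that $y,y'$ lie in one
class and $x,x'$ in one class. The number of lines drops by a factor of $M$. The
number of intersecting pairs drops only by about $M^{4/3}$, because for fixed $z$
the pairs $(y,x)$ lie on a four-dimensional variety. Since $4/3<3/2$, most of the
intersections must occur at a few very rich points. This forces the coefficients
of the linear relations among $z,y,x$ to factor, and we can then absorb them into
the lifts.

Replacing $K$ by a constant power of itself, we may assume that $K$ exceeds any
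given constant. After a projective transformation, any two coplanar lines spanned
by $P$ meet in $\R^3$. Let $p\ge1$ be the largest number of lines of $L$ in a
pencil. Note that $p\le m/K^C$ implies $m\ge K^C$.

A \emph{system} is a set of ordered triples $(z,y,x)$ of distinct points of $P$,
each triple lying on a different line of $L$. We call $z$ the \emph{pivot}. Two
entries determine a triple, so a system has at most $m^2$ triples, and at most
$m$ with a given pivot.

\paragraph{Intersecting pairs of lines.}
We need a form of Theorem~\ref{th:gk} that counts pairs and makes no assumption
on the lines.

\begin{lemma}\label{le:heavy}
Let $\Lambda$ be a set of at most $N$ lines in $\R^3$, where $N\ge2$. Call a
point, plane or regulus \emph{heavy} if it is incident to more than $10\sqrt N$
lines of $\Lambda$.

\noindent(i) There are at most $\sqrt N$ heavy objects of each of the three
kinds, and at most $3N$ incidences between $\Lambda$ and the heavy points.

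\noindent(ii) Only $O(N^{3/2}\log N)$ intersecting pairs of lines of $\Lambda$
are not incident to a common heavy object.
\end{lemma}

\noindent{\bf Proof.}
Two objects of the same kind share at most four lines. Hence $g$ of them have at
most $N+2g^2$ incidences with $\Lambda$. For $g=\lceil\sqrt N\rceil$ this is at
most $5g\sqrt N$, so they cannot all be heavy. Thus $g\le\sqrt N$, and (i)
follows.

For (ii), fix a power of two $r$ with $2\le r\le10\sqrt N$. We count the pairs in
question whose common point $u$ lies on at least $r$ and fewer than $2r$ lines.
If $r=2$, repeatedly select a plane or regulus containing more than $10\sqrt N$
remaining lines, and remove these lines. If $r\ge4$, do the same with planes
containing more than $10r\sqrt N$ remaining lines. We select $g=O(\sqrt N/r)$
surfaces, all of them heavy.

Suppose that $u$ lies on a selected surface. One line of the pair is not
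contained in that surface, and so meets it at most twice. There are therefore at
most $2Ng\cdot2r=O(N^{3/2})$ such pairs. Otherwise no line through $u$ was
removed. By Theorem~\ref{th:gk}, applied to the remaining lines, there are
$O(N^{3/2}/r^2)$ such points $u$, and they carry $O(N^{3/2})$ pairs. Now sum
over $r$. $\Box$

\paragraph{Nearby points.}
We use the following case of a theorem of Barone and Basu~\cite{BB}. Let
$V\subset\R^5$ be a real variety of real dimension at most $k$, defined by
polynomials of degree $O(\Delta)$, and let $F$ have degree $O(E)$, with
$E\ge\Delta$. Then $V\setminus Z(F)$ has $O(\Delta^5E^k)$ connected components.

\begin{lemma}\label{le:near}
There is a constant $C_1$ such that the following holds. Let $\T$ be a system of
at least $m^2/K$ triples, and let $p\le m/K^{C_1}$. Then there are a subsystem
$\T'$ of $\Omega(m^2/K)$ triples and a number $M$, with $K^{120}\le M\le K^{C_1}$,
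for which one can divide the second entries, and separately the third entries,
into classes of $O(m/M)$ points, so that for each $z$ the triples
$(z,y,x)\in\T'$ occupy only $O(M^{11/8})$ pairs of classes.
\end{lemma}

\noindent{\bf Proof.}
We first deal with points on the zero sets of the partitioning polynomials. A
\emph{carrier} of dimension $3$, $2$ or $1$ is, respectively, $\R^3$, a set
$Z(h)$ with $h\ne0$, or a set $Z(h)\cap Z(h')$ with $h,h'$ coprime. We maintain a
subsystem, an integer $\Delta\ge K$, and carriers $W_1,W_2$ of dimensions $a,b$.
The carriers are defined by polynomials of degree at most $\Delta$, and contain
all the second and all the third entries, respectively. Initially $a=b=3$ and
$\Delta=\lceil K\rceil$.

Put $E=\Delta^{120}$. Take generic linear maps $\pi_1:\R^3\to\R^a$ and
$\pi_2:\R^3\to\R^b$. Take partitioning polynomials $f$ for $\pi_1(P)$ and $g$ for
$\pi_2(P)$, of degree at most $E$. In dimension one we choose the polynomial with
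no zero at any of the points.

If a third of the current triples satisfy $f(\pi_1y)=0$, keep only these, replace
$W_1$ by $W_1\cap Z(f\circ\pi_1)$ and $\Delta$ by $E$, and start again. The new
set is a carrier of dimension $a-1$. Indeed, when $a=2$, every factor of
$f\circ\pi_1$ is invariant under translation along the generic line $\ker\pi_1$,
and no nonconstant factor of $h$ is. Proceed in the same way if a third of the
triples satisfy $g(\pi_2x)=0$. There are at most four such replacements. We end
with $\Delta\le K^{O(1)}$ and with at least $3^{-5}|\T|$ triples for which
$f(\pi_1y)\,g(\pi_2x)\ne0$. By symmetry, assume that $a\le b$.

If $b\le2$, then $W_2\subseteq Z(h)$ for some $h\ne0$ of degree at most $\Delta$.
In this case we also discard the triples whose line lies in $Z(h)$. To count
them, consider the complex irreducible components of this surface. A plane
contains at most $p$ lines of $L$ through each pivot. A component of degree
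$d\ge2$ contains at most $d^2$ lines through a point $z$, unless it is a cone
with vertex $z$. (Apply B\'ezout's theorem to the homogeneous parts of its
equation at $z$.) Such a component has at most one vertex. Hence we discard at
most $3\Delta^2pm$ triples, which is less than half of them if $C_1$ is large.
Let $\T'$ consist of the remaining triples.

Put $M=E^b$. The classes of third entries are given by the cells of $g$. The
classes of second entries are obtained by splitting each cell of $f$ evenly into
$E^{b-a}$ parts. All classes have $O(m/M)$ points.

Fix $z$, write $x=z+t(y-z)$, and put
\[
F(y,t)=f(\pi_1y)\,g\bigl(\pi_2(z+t(y-z))\bigr).
\]
If $b=3$, let $V=W_1\times\R$, which has dimension at most $a+1$. If $b\le2$, let
$c(y)$ be the sum of the squares of the coefficients of the polynomial
$t\mapsto h(z+t(y-z))$, and let
\[
V=\{(y,t,w)\mid y\in W_1,\ h(z+t(y-z))=0,\ w\,c(y)=1\}.
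\]
This variety has finite fibers over $W_1$, so its dimension is at most $a$. In
both cases each triple of $\T'$ with pivot $z$ gives a point of
$V\setminus Z(F)$, and the component of this point determines the cells of $y$
and $x$. The number of occupied pairs of classes is thus
$O(\Delta^5E^{a+1}E^{3-a})=O(\Delta^5M^{4/3})$ if $b=3$, and
$O(\Delta^5E^aE^{b-a})=O(\Delta^5M)$ otherwise. Finally,
$\Delta^5\le M^{1/24}$. $\Box$

\paragraph{Factoring the coefficients.}
The next lemma is the heart of the proof.

\begin{lemma}\label{le:rank}
There is a constant $C_2$ such that the following holds. Let $\T$ be a system of
at least $m^2/K$ triples, and let $p\le m/K^{C_2}$. Then there are two lifts of
$P$, written $z\mapsto\hat z$ and $y\mapsto\hat y$, such that
$x=[\hat z+\hat y]$ for at least $m^2/K^{C_2}$ triples $(z,y,x)\in\T$.
\end{lemma}

\noindent{\bf Proof.}
Apply Lemma~\ref{le:near}. A \emph{close pair} consists of distinct triples
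$(z,y,x)$ and $(z,y',x')$ of $\T'$, with $y,y'$ in the same class and $x,x'$ in
the same class. By the Cauchy--Schwarz inequality, the number $J$ of ordered
close pairs satisfies
\begin{equation}\label{eq:J}
J\ge\frac{|\T'|^2}{O(mM^{11/8})}-|\T'|=\Omega\left(\frac{m^3}{K^2M^{11/8}}\right).
\end{equation}
Let $\ell\ne\ell'$ be the lines of the two triples, and put $\lambda=yy'$ and
$\mu=xx'$. These are distinct lines in the plane of $\ell$ and $\ell'$, and
neither passes through $z$. Denote their common point by $u$. The set $\Lambda$
of all these lines $\lambda$ and $\mu$ has size at most $N=O(m^2/M)$, and
$N\le m^2$. Define heavy objects as in Lemma~\ref{le:heavy}. There are at most
$m$ of each kind. We show that $u$ is heavy for most close pairs, by bounding the
three other possibilities.

\medskip\noindent\emph{No heavy object is incident to both $\lambda$ and $\mu$.}
The lines $\lambda,\mu$ determine $y,y',x,x'$, and hence the close pair, up to
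$K^4$ choices. By Lemma~\ref{le:heavy}(ii) and $\log m\le K$, there are
$O(K^5m^3/M^{3/2})$ such close pairs. Since $M^{1/8}\ge K^{15}$, this is at most
$J/10$.

\medskip\noindent\emph{The plane of $\lambda$ and $\mu$ is heavy.}
Two planes share at most one line. Hence there are at most $2m^2$ incidences
between the lines of $\T'$ and the heavy planes. Given $\ell$ and the plane,
there are at most $p$ choices of $\ell'$. We get at most $2m^2p$ close pairs.

\medskip\noindent\emph{A heavy regulus $R$ contains $\lambda$ and $\mu$.}
The plane of $\lambda$ and $\mu$ meets $R$ only in $\lambda\cup\mu$, so
$\ell\not\subset R$. For a triple $(z,y,x)\in\T'$ with line $\ell$, let
$\nu(\ell)$ be the number of heavy reguli that contain $y$ and $x$ but not
$\ell$. Given $\ell$ and $R$, the line $\lambda$ is one of the two lines of $R$
through $y$, and then there are at most $K$ choices of $y'$. So there are at most
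$2K\sum_\ell\nu(\ell)$ close pairs of this kind.

We claim that two distinct reguli $R,R'$ are both counted in $\nu(\ell)$ for at
most $6mp$ lines $\ell$. For such a line we have $z\notin R$. Hence exactly one
quadric $Q$ in the linear family spanned by $R$ and $R'$ passes through $z$. It
contains $z$, $y$ and $x$, so it contains $\ell$. If $Q$ is smooth at $z$, or has
rank at most two, then the lines of $Q$ through $z$ lie in at most two pencils.
Otherwise $Q$ is a cone of rank three with vertex $z$. Since $R$ is nonsingular,
the family has at most four singular members, so this happens for at most four
pivots. The total is at most $2pm+4m$, as claimed.

It follows that $\sum\nu(\ell)(\nu(\ell)-1)\le6m^3p$. By the Cauchy--Schwarz
inequality, $\sum\nu(\ell)\le m^2+(6m^5p)^{1/2}$.

\medskip
If $C_2$ is large, each of the last two cases also gives at most $J/10$ close
pairs. Hence $u$ is heavy for at least $J/2$ close pairs.

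Now fix any lift $q\mapsto v_q$ of $P$. For $(z,y,x)\in\T'$, define
$\alpha(z,y)\ne0$ by $x=[v_z+\alpha(z,y)v_y]$. For a close pair, subtracting the
expressions for $x$ and $x'$ gives
\[
u=[\alpha(z,y)v_y-\alpha(z,y')v_{y'}].
\]
Thus $(y,y',u)$ determines the ratio $\alpha(z,y)/\alpha(z,y')$. By
Lemma~\ref{le:heavy}(i), at most $3NK^2$ triples $(y,y',u)$ with $u$ heavy can
occur. A close pair is determined by $(z,y,y')$. So, by the Cauchy--Schwarz
inequality and (\ref{eq:J}), at least $J^2/(12NK^2)\ge m^4/K^{O(1)}$ quadruples
$(z,z',y,y')$ satisfy
\[
\frac{\alpha(z,y)}{\alpha(z,y')}=\frac{\alpha(z',y)}{\alpha(z',y')}.
\]
Fix the most frequent pair $(z',y')$. Put $\hat z=v_z/\alpha(z,y')$ and
$\hat y=v_y\,\alpha(z',y)/\alpha(z',y')$ whenever these are defined, and choose
the other lifts arbitrarily. Then $x=[\hat z+\hat y]$ for at least
$m^2/K^{O(1)}$ triples. $\Box$

\paragraph{Removing the last scalar.}
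Choose one triple on each line of $L$, and apply Lemma~\ref{le:rank} to this
system. Apply it again to the resulting triples, with $K^{C_2}$ in place of $K$
and with the roles of $z$ and $x$ exchanged. We obtain $m^2/K^{O(1)}$ triples and
four lifts for which
\[
x=[\hat z+\hat y],\qquad z=[\tilde x+\tilde y].
\]
Write $\tilde y=-t(y)\hat y$, where $t(y)\ne0$. For each triple we have
$\tilde x=\gamma(\hat z+\hat y)$ for some $\gamma$. The vector
$\gamma\hat z+(\gamma-t(y))\hat y$ represents $z$, so $\gamma=t(y)$. That is,
\begin{equation}\label{eq:aff}
\tilde x=t(y)(\hat z+\hat y).
\end{equation}
It remains to make $t$ constant. We use Elekes's theorem on rich lines in
grids~\cite{El}, with the polynomial bounds of Petridis, Roche-Newton, Rudnev and
Warren~\cite{PRRW}.

\begin{theorem}[\cite{El,PRRW}]\label{th:el}
Let $S\subset\R$ with $|S|\le n$, and let $H\ge2$. Among any $n/H$ nonvertical
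lines that each contain at least $n/H$ points of $S\times S$, at least
$n/H^{O(1)}$ are parallel or concurrent.
\end{theorem}

Let $\phi$ be a generic linear functional on $\R^4$, and let $S$ consist of the
at most $2m$ numbers $\phi(\hat z)$ and $\phi(\tilde x)$. There is a set $Y$ of
$m/K^{O(1)}$ points, each of which is the second entry of at least $m/K^{O(1)}$
of our triples. By (\ref{eq:aff}), the distinct lines
\[
\eta=t(y)\bigl(\xi+\phi(\hat y)\bigr),\qquad y\in Y,
\]
in the $(\xi,\eta)$-plane each contain that many points of $S\times S$. By
Theorem~\ref{th:el}, at least $m/K^{O(1)}$ of them are parallel or concurrent.

Suppose that they are concurrent. Then the corresponding points
$(1/t(y),\phi(\hat y))$ are collinear and have distinct first coordinates. As
$\phi$ is generic, the points $(1/t(y),\hat y)\in\R^5$ are collinear too, and
hence so are the points $y$. This is impossible, because $m/K^{O(1)}>K$ when $C$
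is large.

So $t$ takes a single value $\tau$ on $m/K^{O(1)}$ points of $Y$. Putting
$\hat x=\tilde x/\tau$ proves (a).

In (a) we have $m^2/K^{O(1)}$ pairs $(\hat z,\hat y)$, taken from two sets of
size $m$, with at most $m$ distinct sums. The Balog--Szemer\'edi--Gowers theorem
and the Pl\"unnecke--Ruzsa inequalities (see~\cite{TV}) give a set $A$ of at
least $m/K^{O(1)}$ vectors $\hat y$ with $|A\pm A|\le K^{O(1)}|A|$. This proves
(b), after increasing $C$. $\Box$

\section{Application: The orchard problem in three dimensions}

\begin{theorem}\label{th:orch}
Let $0<\eps<1/2$, let $m\ge m_0(\eps)$, and put $K=\exp((\log m)^{1/2-\eps})$.
Let $P$ be a set of $m$ points in $\R^3$, with at most $K$ on any line and at
most $m\exp(-\sqrt{\log m})$ on any plane. Then $P$ has at most $m^2/K$ collinear
triples.
\end{theorem}

The proof uses the following quantitative form of Freiman's theorem, stated here
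for the torsion-free group $\R^4$.

\begin{theorem}[Raghavan~\cite{Rag}]\label{th:fr}
Let $\eps>0$, and let $A\subset\R^4$ be finite, with $|A+A|\le H|A|$. Put
$d=\lceil C_\eps(\log2H)^{1+\eps}\rceil$, for a suitable constant $C_\eps\ge1$.
Then $A$ is covered by at most $e^d$ translates of a set $Q=\psi(B\cap\Z^{d'})$
with $|Q|\le e^d|A|$. Here $d'\le d$, the set $B\subset\R^{d'}$ is a symmetric
convex body, and $\psi:\Z^{d'}\to\R^4$ is a homomorphism.
\end{theorem}

The earlier theorem of Sanders and Konyagin~\cite{San} has $3+\eps$ in place of
$1+\eps$. Using it instead gives Theorems~\ref{th:orch} and~\ref{th:inc} with
$1/6-\eps$ in place of $1/2-\eps$.

\begin{lemma}\label{le:K}
Under the assumptions of Theorem~\ref{th:inv}, we have
$\log m=O_\eps((\log K)^{2+\eps})$, for every $\eps>0$.
\end{lemma}

\noindent{\bf Proof.}
Apply Theorem~\ref{th:fr}, with $H=K^C$, to the set $A$ of
Theorem~\ref{th:inv}(b). Some translate of $Q$ contains a subset $A_0\subseteq A$
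with $|A_0|\ge e^{-d}|A|$. Thus $|A_0|\le|Q|\le e^{2d}|A_0|$.

For a symmetric convex body $B'$ and $t\ge1$, the set $tB'\cap\Z^{d'}$ is covered
by $(2t+1)^d$ translates of $B'\cap\Z^{d'}$. To see this, take a maximal subset
whose translates of $B'/2$ are disjoint, and compare volumes.

Put $h=\lceil K(5e^2)^d\rceil$, and suppose that $|Q|>(2h+1)^d$. The covering
bound shows that $\psi((B/h)\cap\Z^{d'})$ contains a vector $w\ne0$. The set
$A_0+\{0,w,\ldots,hw\}$ lies in a translate of $\psi(2B\cap\Z^{d'})$, so its size
is at most $5^d|Q|\le(5e^2)^d|A_0|$. Hence one of its elements has more than $K$
representations $a+jw$. The corresponding vectors $a$ lie on a line in $\R^4$,
and represent more than $K$ collinear points of $P$, a contradiction.

Therefore $e^{-d}m/K^C\le|Q|\le(2h+1)^d$. This gives $\log m=O(d^2)$, and the
lemma follows after halving $\eps$. $\Box$

\medskip\noindent{\bf Proof of Theorem~\ref{th:orch}.}
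If there are more than $m^2/K$ collinear triples, then at least $m^2/K^4$ lines
contain three points of $P$. For large $m$, the assumptions of
Theorem~\ref{th:inv} hold with $K^4$ in place of $K$. Lemma~\ref{le:K} then gives
$\log m=O((\log m)^{(1/2-\eps)(2+\eps)})$, which is false for large $m$. $\Box$

\medskip
For points on a surface, Freiman's theorem is not needed and the bound is much
stronger.

\begin{theorem}\label{th:surf}
For any $\delta>0$ and any degree $D$ there is $c>0$ with the following property.
Let $P$ be a set of $m$ points on an algebraic surface of degree $D$ in $\R^3$,
with at most $m^c$ on any line and at most $m^{1-\delta}$ on any plane. Then
$O(m^{2-c})$ lines contain three or more points of $P$.
\end{theorem}

\noindent{\bf Proof.}
Suppose that $m$ is large and there are at least $m^{2-c}$ such lines. If $c$ is
small, Theorem~\ref{th:inv} applies with $K=m^c$. The resulting set $A$ lies on
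the cone $V\subset\cplx^4$ over the surface, and $|A-A|\le K^Cm$.

Consider an irreducible variety $W\subseteq V$ of degree $O_D(1)$ that contains a
subset $B\subseteq A$ of size at least $m/K^{O(1)}$. We start with a suitable
component of $V$. Call a vector \emph{popular} if it has at least
$|B|^2/(2K^Cm)$ representations as a difference of elements of $B$. At least half
of the pairs in $B\times B$ have a popular difference.

If $W+w\ne W$ for some popular $w$, then $W\cap(W+w)$ has smaller dimension, has
degree $O_D(1)$, and contains $m/K^{O(1)}$ points of $B$. We then replace $W$ by
a suitable component of this intersection. After at most three such steps, every
popular vector lies in $U=\{w\mid W+w=W\}$. This is an algebraic subgroup of
$\cplx^4$, and hence a linear subspace. For some $b\in B$, the flat
$b+U\subseteq V$ contains half of $B$.

Since $V$ is a cone, it contains the linear span of this flat, so the span is a
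proper subspace. Thus $m/K^{O(1)}$ points of $P$ are coplanar. For small $c$ this
exceeds $m^{1-\delta}$, a contradiction. $\Box$

\section{Application: Incidences with few coplanar lines}

\begin{theorem}\label{th:inc}
Let $P$ be a set of $m$ points and $L$ a set of $n$ lines in $\R^3$, with at most
$s$ lines in any pencil. Put $\rho=2+n^{3/4}/m^{1/2}$. Then, for any
$0<\eps<1/2$,
\[
I(P,L)=O\left(m^{1/2}n^{3/4}\exp\bigl(-(\log\rho)^{1/2-\eps}\bigr)+m+n\right),
\]
where the implied constant depends on $s$ and $\eps$. In particular, the bound
holds if no plane contains more than $s$ lines of $L$.
\end{theorem}

Throughout this section, constants may depend on $s$ and $\eps$. We write
$\Phi(x)=\exp((\log x)^{1/2-\eps})$ for $x\ge1$.

\begin{lemma}\label{le:cell}
If, in addition, every line of $L$ contains at least three points of $P$, then
$I(P,L)=O(m^2/\Phi(m))$.
\end{lemma}

\noindent{\bf Proof.}
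Put $K=\Phi(m)$, and suppose that $m$ is large and $I(P,L)\ge m^2/K$. Repeatedly
delete a point that lies on fewer than $m/(4K)$ lines, together with the lines
that are left with only two points. Each step destroys fewer than $3m/(4K)$
incidences, so at least $m^2/(4K)$ survive. The number $m_1$ of surviving points
is at least $m/(4K)$.

Let $\lambda$ be any line, containing $t$ surviving points. Through these points
pass at least $tm/(8K)$ distinct surviving lines other than $\lambda$. Each of
them contains a point of $P$ off $\lambda$. The lines that join one such point to
$\lambda$ lie in a pencil, so $tm/(8K)\le sm$. Hence $t\le8sK$, and at least
$m^2/(32sK^2)$ lines survive.

The surviving configuration satisfies the assumptions of Theorem~\ref{th:inv},
with $32sK^2$ in place of $K$. As before, this contradicts Lemma~\ref{le:K} for
large $m$. $\Box$

\medskip\noindent{\bf Proof of Theorem~\ref{th:inc}.}
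Write $I=I(P,L)$ and $r=I/m$. We may assume that $I\ge C_0(m+n)$, for a large
constant $C_0$. Take a square-free partitioning polynomial $f$ for $P$, of degree
at most
\[
D=\left\lfloor\min\{I/(100n),\,m^{1/3}\}\right\rfloor\ge1.
\]

\paragraph{Incidences on the zero set.}
Lines not contained in $Z(f)$ give at most $nD$ incidences on $Z(f)$. The lines
of $Z(f)$ through a point where $\nabla f\ne0$ lie in a pencil, and so give at
most $sm$ incidences in total. A line of $Z(f)$ on which $\nabla f$ does not
vanish identically has at most $D$ points where $\nabla f=0$. This gives at most
$nD$ further incidences.

There remain the $N\le D^2$ lines on which both $f$ and $\nabla f$ vanish. For
$2s+2\le t\le N$, keep each of them independently with probability $(2s+2)/t$.
With probability at least $1/2$, a given $t$-rich point retains more than $s$
lines, and hence three noncoplanar ones. The joints theorem~\cite{GKj} says that
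$N'$ lines have $O(N'^{3/2})$ points of this kind. So there are $O((N/t)^{3/2})$
$t$-rich points. Summing over dyadic $t$, these lines have $O(m+D^3)=O(m)$
incidences with $P$.

Altogether, at most $2nD+O(m)\le I/4$ incidences occur on $Z(f)$.

\paragraph{Incidences within the cells.}
Each line meets at most $D+1$ cells. The pairs of a line and a cell in which the
line has at most two points account for at most $4nD\le I/4$ incidences. There
are $O(D^3)$ cells, each with at most $\mu$ points, for some $\mu\ge1$ with
$\mu=O(m/D^3)$. Applying Lemma~\ref{le:cell} in each cell, we get
\[
I=O\bigl(D^3\mu^2/\Phi(\mu)\bigr),\qquad\text{so}\qquad r=O\bigl(\mu/\Phi(\mu)\bigr).
\]
It follows that $\mu=\Omega(r)$, and then that $\mu=\Omega(r\Phi(r))$. Since
$r\ge C_0$ is large, we cannot have $D=\lfloor m^{1/3}\rfloor$. Hence
$D=\Omega(I/n)$, and $r\Phi(r)=O(mn^3/I^3)$. Equivalently,
\[
r=O\left(\frac{n^{3/4}}{m^{1/2}\,\Phi(r)^{1/4}}\right).
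\]
Either $r\le\sqrt\rho$, or $\Phi(r)\ge\Phi(\sqrt\rho)$. In both cases
$r=O(\rho/\Phi(\sqrt\rho)^{1/4})$. Multiplying by $m$, and running the argument
with $\eps/2$ in place of $\eps$, we obtain the asserted bound. $\Box$

\section{The exponent $1/2$ is optimal}\label{sec:low}

The following construction is a variant of those of Behrend~\cite{Beh} and of
Solymosi and Stojakovi\'c~\cite{SoSt}. Like the one of Solomon and
Zhang~\cite{SoZ}, it places the lines on a quadric that contains no plane.

\begin{theorem}\label{th:low}
For each fixed $k\ge3$ there are arbitrarily large configurations of $m$ points
and $n\ge m^2\exp(-O(\sqrt{\log m}))$ lines in $\R^3$, in which each of the lines
contains exactly $k$ of the points. No line contains more than $k$ of the points,
and each plane contains at most two of the lines and $\exp(O(\sqrt{\log m}))$ of
the points.
\end{theorem}

\noindent{\bf Proof.}
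Let $H=2^d$. For $a,v\in\{1,\ldots,H\}^d$, the triple $(|a|^2,a\cdot v,|v|^2)$
takes at most $(dH^2)^3$ values. Let $(c_0,c_1,c_2)$ be the most frequent one.
For each pair $(a,v)$ that attains it, take the line $\{(t,a+tv)\mid t\in\R\}$ in
$\R^{1+d}$, and its points with $t=1,\ldots,k$. Then
\[
n\ge H^{2d}/(dH^2)^3=2^{2d^2-O(d)},\qquad \sqrt n\le m\le k((k+1)H)^d=2^{d^2+O(d)},
\]
which gives the bound on $n$.

All the lines lie on the quadric $|x|^2=c_0+2c_1t+c_2t^2$. Its slices with $t$
constant are bounded, so they contain no lines, and the quadric contains no
$2$-flat. Hence each $2$-flat contains at most two of our lines. A line through
three of our points lies on the quadric, so it meets each slice once and contains
at most $k$ of the points. A $2$-flat projects injectively onto some coordinate
plane, so it contains at most $((k+1)H)^2$ of the points. A generic projection to
$\R^3$ preserves all these properties. $\Box$

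\medskip
With $k=3$, this shows that $1/2-\eps$ cannot be replaced by $1/2+\eps$ in the
bound of Theorem~\ref{th:orch}. The same holds for Theorem~\ref{th:inc}. In the
construction we have $I(P,L)=kn\ge k(m+n)/2$, $\rho=m^{1-o(1)}$, and
\[
m^{1/2}n^{3/4}=n\,(m^2/n)^{1/4}\le n\exp\bigl(O(\sqrt{\log m})\bigr).
\]
With the exponent $1/2+\eps$, the bound would be $O(m+n)$ for large $m$, with a
constant independent of $k$. This fails when $k$ is large.

\medskip\noindent{\bf Remarks.}
{\bf (1)} By generic projection, Theorems~\ref{th:orch} and~\ref{th:inc} hold in
$\R^d$ for every $d\ge3$.

\smallskip\noindent{\bf (2)}
The construction has $m=n^{1/2+o(1)}$. For $m=n$ we expect a power saving in
Theorem~\ref{th:inc}, and the gap to the lower bound of~\cite{SoZ} remains open.
Erd\H{o}s's conjecture for planar sets is also not settled here, since in the
plane the intersection of $yy'$ and $xx'$ carries no information.

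\end{document}
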